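\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\ch}{\mathsf{CH}}
\newcommand{\gch}{\mathsf{GCH}}
\newcommand{\gma}{\mathsf{GMA}}
\newcommand{\rst}{\restriction}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\mcT}{\mathcal{T}}
\DeclareMathOperator{\cof}{cf}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rng}{rng}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{claim}[lemma]{Claim}

\begin{document}

\begin{abstract}
If it is consistent that some cardinal is strong up to a Mahlo cardinal, then $\gch$ is consistent with Chang's conjecture $(\aleph_3,\aleph_2)\chang(\aleph_2,\aleph_1)$. Hence this principle, which had been obtained from a huge cardinal, does not imply the existence of an inner model with a Woodin cardinal, or even of $0^\P$.

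The same hypothesis gives $(\mu^+,\mu)\chang(\aleph_2,\aleph_1)$ for any prescribed regular $\mu\ge\aleph_2$ below the strong cardinal.
\end{abstract}

\title[Chang's conjecture below a Woodin cardinal]{Traces of iterations and Chang's conjecture below a Woodin cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

The principle $(\mu^+,\mu)\chang(\kappa^+,\kappa)$ says that for every $F:[\mu^+]^{<\omega}\to\mu^+$ there is a set $x\subseteq\mu^+$ closed under $F$ with $|x|=\kappa^+$ and $|x\cap\mu|=\kappa$. Silver obtained the first instance, $(\aleph_2,\aleph_1)\chang(\aleph_1,\aleph_0)$, from an $\omega_1$-Erd\H{o}s cardinal; see Kanamori-Magidor \cite{km}. This paper is about the next one,
\begin{equation}\label{e.cc}
(\aleph_3,\aleph_2)\chang(\aleph_2,\aleph_1).
\end{equation}

The upper bound for (\ref{e.cc}) in the literature is a huge cardinal, by the method of Kunen \cite{ku}; see Foreman \cite{fo}. The lower bounds are far smaller. Schindler \cite{s2} derived an inner model with $o(\kappa)\ge\kappa^{+\omega}$ from (\ref{e.cc}) and $\ch$, and Cox \cite{cox} derived a weak repeat measure from (\ref{e.cc}) alone. Whether (\ref{e.cc}) implies that there is an inner model with a Woodin cardinal is Problem~2 of the 2014 AIM list \cite{aim}. The question is also raised in Adolf \cite[\S5]{ad}, where projective determinacy is derived from $\gch$ and a Chang conjecture involving infinitely many cardinals. We show that the answer is negative.

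Our construction has a parallel in the mechanism by which Caicedo-Zeman \cite{cz} transfer mice to inner models. It combines two observations.
\begin{enumerate}
\item The inverse of the collapse of a suitable elementary substructure is an iteration map.
\item This map can be decoded from the trace of the substructure on the ordinals. So an inner model containing the trace contains that piece of the iteration.
\end{enumerate}
In \cite{cz} the pieces are whole extenders, and this forces the core model of the inner model to be universal.

We work with traces of bounded size. Adjoining all such traces to an iterate of the universe gives a model of $\mathsf{ZF}$ that sees every small piece of the iteration. We prove that at a limit stage of countable cofinality, the theory of this model retains only a bounded amount of information about the extenders used, however long they are. This allows a kind of converse to (1): we build an elementary substructure as an iterate, of length $\omega_2$, of a hull of size $\aleph_1$. At countable limits we can add all countable sequences without adding any small ordinals.

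\subsection{Main result}

For regular $\mu$ and inaccessible $\theta>\mu$, the {\bf Silver collapse} $\bbS(\mu,\theta)$ consists of the functions $p$ of size at most $\mu$ whose domain is contained in $\theta\times\eta$ for some $\eta<\mu$, and which satisfy $p(\alpha,\xi)\le\alpha$. It is ordered by reverse inclusion. It is ${<}\mu$-closed and $\theta$-c.c., and forces $\theta=\mu^+$. We identify a generic filter with its union $G:\theta\times\mu\to\theta$.

A poset has the {\bf stationary $\aleph_2$-c.c.} if for every sequence $\langle p_i\mid i<\omega_2\rangle$ of conditions there are a club $E\subseteq\omega_2$ and a regressive function $f$ on $\{i\in E\mid\cof(i)=\omega_1\}$ such that $p_i,p_{i'}$ are compatible whenever $f(i)=f(i')$. We write $\gma$ for the following generalization of Martin's axiom:
\begin{quote}
Let $\bbP$ be a poset of size at most $\aleph_2$ with the stationary $\aleph_2$-c.c., in which compatible pairs and descending $\omega$-sequences have greatest lower bounds. Then any $\aleph_2$ dense subsets of $\bbP$ are met by a filter.
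\end{quote}

\begin{fact}[Shelah \cite{sh}; see also {\cite[Theorem 1.4]{cdmms}}]\label{f.gma}
$\ch+\gma$ can be forced by a poset of size less than the first inaccessible cardinal.
\end{fact}

We say that $\lambda$ is strong up to $\Omega$ if $\lambda<\Omega$ and $\lambda$ is $\nu$-strong for all $\nu<\Omega$.

\begin{theorem}\label{t.main}
Assume $\ch+\gma$, and let $\lambda$ be strong up to a Mahlo cardinal $\Omega$. Let $\mu$ be regular with $\aleph_2\le\mu<\lambda$. Then there are stationarily many inaccessible $\theta<\Omega$ such that the following hold whenever $G$ is $\bbS(\mu,\theta)$-generic over $V$:
\begin{itemize}
\item[(a)] $L[G]$ and $V$ have the same cardinals $\le\mu$, and $\theta=\mu^{+L[G]}$.
\item[(b)] $L[G]\models(\mu^+,\mu)\chang(\aleph_2,\aleph_1)$.
\end{itemize}
\end{theorem}

Note that the model in (b) is $L[G]$, not $V[G]$. The proof occupies Sections~\ref{s.back} and~\ref{s.main}.

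\subsection{Applications}

\begin{corollary}\label{c.con}
If $\zfc$ is consistent with a cardinal that is strong up to a Mahlo cardinal, then the following theories are consistent:
\begin{itemize}
\item[(a)] $\zfc+\gch+(\aleph_3,\aleph_2)\chang(\aleph_2,\aleph_1)$.
\item[(b)] $\zfc+(\aleph_4,\aleph_3)\chang(\aleph_2,\aleph_1)$.
\end{itemize}
\end{corollary}

\begin{proof}
Small forcing preserves the hypothesis, so by Fact~\ref{f.gma} we may apply Theorem~\ref{t.main} with $\mu=\aleph_2$ or $\mu=\aleph_3$. Suppose $\mu=\aleph_2$. In $V[G]$ we have $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$. These pass to $L[G]$, which has the same cardinals $\le\aleph_3$. The rest of $\gch$ holds in $L[G]$ because $G$ is coded by a subset of $\omega_3$.
\end{proof}

Eskew-Hayut \cite{eh} obtained (b) from a $(+2)$-subcompact cardinal and asked for its strength. Recall that $0^\P$ is the sharp for an inner model with a strong cardinal.

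\begin{corollary}
The theory in Corollary~\ref{c.con}{\rm(a)}, if consistent, proves neither that there is an inner model with a Woodin cardinal nor that $0^\P$ exists.
\end{corollary}

\begin{proof}
Either statement yields a set model of $\zfc$ with a strong cardinal below a Mahlo cardinal: cut the inner model at its Woodin cardinal, or cut $0^\P$ at the critical point of its top measure. By Corollary~\ref{c.con}, the theory would then prove its own consistency.
\end{proof}

\subsection{Sources}

The closest earlier work is Mitchell's construction \cite{mi} of a sharp for the Chang model from an extender of length $\kappa^{+\omega_1}$. It rests on Gitik's discovery that countable sequences of indiscernibles need not reveal a long extender. The device behind this, which is to compare $n$-th coordinates up to a finite rank tending to infinity with $n$, goes back to Gitik \cite{gi}. Lemma~\ref{l.omega} is a version of that device, proved by collapsing hulls, in which each factor may itself be a long iteration.

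Studying an extension of a limit model from inside the earlier models is the method of Dehornoy \cite{de}. Our composition of types is in the style of Feferman-Vaught \cite{fv}. The iteration in Subsection~\ref{ss.b} follows the pattern associated with Radin forcing; see Mitchell \cite{mi2}. The final step is Silver's master condition argument, with $\gma$ in place of Martin's axiom. The parallel with \cite{cz} is described above; we do not use their theorems or any core model theory.

\section{Traces and background ultrapower theory}\label{s.back}

From now on we assume the hypotheses of Theorem~\ref{t.main}. We use the standard fact that linear iterations of $V$ by extenders with well-founded ultrapowers are well-founded.

\begin{definition}
A {\bf block} is an elementary embedding $j$ of $V$ into a transitive class such that $j$ is the identity or has critical point $\lambda$, $j(\lambda)<\Omega$, and every element of the target is of the form $j(f)(\xi)$, where $f$ is a function on $\lambda$ and $\xi<j(\lambda)$.

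An ordinal $\nu\in[\lambda,j(\lambda)]$ {\bf supports} $j$ if it is closed under G\"odel pairing and $\xi$ can always be taken below $\nu$.
\end{definition}

A block is an extender ultrapower, and we identify it with its restriction to $\mathcal P(\lambda)$, an element of $V_\Omega$. We write $jk$ for $j\circ k$, and put
\[
M_j=j(V_\Omega),\qquad S_j={}^\lambda j(\lambda),\qquad N_j=M_j(S_j).
\]
Here $S_j$ is computed in $V$, and $M(S)$ denotes $\bigcup_{\alpha<\Omega}L_\Omega(V^M_\alpha,S)$. The elements of $S_j$ are the {\bf traces} of $j$.

We regard $N_j$ as a structure with predicates for $M_j$ and $S_j$. It satisfies $\mathsf{ZF}$ in this language, and each of its elements is definable in it from a trace and a parameter $j(c)$ with $c\in V_\Omega$. The ordinal $\lambda$ is definable in $N_j$ as the common domain of the traces. So each $g\in{}^\lambda\lambda$ is definable from $j(g)$.

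Fix the following notation:
\begin{itemize}
\item $\iota$ is the identity function on $\lambda$.
\item The {\bf join} $\bigoplus_na_n$ of countably many traces sends $\omega\xi+n$ to $a_n(\xi)$.
\item The {\bf truncation} of $a$ at $\gamma$ replaces the values $\ge\gamma$ of $a$ by $0$.
\item For $a\in S_j$ and $b\in S_k$, we let $a*b=j(b)\circ a$. This depends on $j$, which will be clear from the context. The operation acts coordinatewise on tuples, and $A*B=\{a*b\mid a\in A,\ b\in B\}$.
\end{itemize}
Regarding $a*b$ as a trace of $jk$, the operation $*$ is associative, and $a*\iota=a$. For $g\in{}^\lambda\lambda$ we have
\begin{equation}\label{e.g}
(a*b)\circ g=(a\circ g)*b,\qquad a*(b\circ g)=(j(g)\circ a)*b.
\end{equation}
For $a_n\in S_j$ and $b_n\in S_k$ we have
\begin{equation}\label{e.join}
\textstyle\bigoplus_n(a_n*b_n)=a*\bigoplus_nb_n,\quad\text{where }a(\omega\xi+n)=\omega a_n(\xi)+n.
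\end{equation}

The next lemma is the form in which we decode an embedding from traces.

\begin{lemma}\label{l.decode}
Let $j,k$ be blocks.
\begin{itemize}
\item[(a)] If $\nu$ supports $j$, then every $F:\lambda\to j(x)$ equals $j(f)\circ a$ for some $f:\lambda\to x$ and $a\in{}^\lambda\nu$.
\item[(b)] $jk$ is a block, and $S_{jk}=S_j*S_k$.
\item[(c)] For $a\in S_j$, $b\in S_k$ and $c\in V_\Omega$, the structure $N_{jk}$ and its elements $a*b$ and $jk(c)$ are definable over $N_j$ from $a$ and $j(\langle k,b,c\rangle)$, by formulas that do not depend on $j$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), write $F(\xi)=j(f_\xi)(\eta_\xi)$ with $f_\xi:\lambda\to x$ and $\eta_\xi<\nu$. Using G\"odel pairing, let $f(\langle\xi,\eta\rangle)=f_\xi(\eta)$ and $a(\xi)=\langle\xi,\eta_\xi\rangle$.

An element of the target of $jk$ is $j(F)(\xi)$, where $F$ maps $\lambda$ into the target of $k$. By (a) we have $F=k(f)\circ b$, so the element is $jk(f)(j(b)(\xi))$. Thus $jk$ is a block. Applying (a) with $x=k(\lambda)$ gives the rest of (b). It also shows that whenever $\nu$ supports $j$,
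\begin{equation}\label{e.sjk}
S_{jk}=\{F\circ u\mid F\in j(S_k),\ u\in{}^\lambda\nu\}.
\end{equation}
Since $M_{jk}$ is the ultrapower of $M_j$ by $j(k)$, clause (c) follows from (\ref{e.sjk}) with $\nu=j(\lambda)$.
\end{proof}

Let $\bar a,\bar a'$ be finite tuples of equal length from $S_j,S_{j'}$ respectively. We write $(j,\bar a)\equiv_0(j',\bar a')$ if for all formulas $\varphi$ and all $c\in V_\Omega$,
\[
N_j\models\varphi(\bar a,j(c))\iff N_{j'}\models\varphi(\bar a',j'(c)).
\]
We write $(j,\bar a)\equiv_{m+1}(j',\bar a')$ if for every $b\in S_j$ there is $b'\in S_{j'}$ with $(j,\bar a,b)\equiv_m(j',\bar a',b')$, and conversely. By induction on $m$, the relation $\equiv_{m+1}$ refines $\equiv_m$. Also, $\equiv_m$ persists if we replace $\bar a,\bar a'$ by tuples of traces defined by the same formula from $\bar a,j(c)$ and from $\bar a',j'(c)$.

\begin{definition}
A block $j$ is {\bf small} if some $\nu<j(\lambda)$ supports $j$ and has the following property. In some generic extension of $V$ there is a filter $g$, generic over $M_j$ for a poset in $V^{M_j}_{j(\lambda)}$, such that $({}^\lambda\nu)^V\in M_j[g]$.
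\end{definition}

Fix a regular $\Theta$ much larger than $\Omega$. A {\bf hull} is an elementary substructure of $H_\Theta$ having $\lambda$, $\Omega$ and the set of small blocks as elements.

\begin{lemma}\label{l.finite}
\begin{itemize}
\item[(a)] If $(j,\bar a)\equiv_0(j',\bar a')$, then $(jk,\bar a*\bar b)\equiv_0(j'k,\bar a'*\bar b)$.
\item[(b)] If $j$ is small, $(j,\bar a)\equiv_m(j',\bar a')$ and $(k,\bar b)\equiv_m(k',\bar b')$, then
\[
(jk,\bar a*\bar b)\equiv_m(j'k',\bar a'*\bar b').
\]
\item[(c)] The pairs $(j,\bar a)$ with $j$ small lie in fewer than $\Omega$ classes of $\equiv_m$.
\end{itemize}
\end{lemma}

\begin{proof}
Clause (a) follows from Lemma~\ref{l.decode}(c).

Let $\nu$ witness that $j$ is small, and let $U={}^\lambda\nu$. If $g$ is as in the definition, then $\bar a\in M_j[g]$ by Lemma~\ref{l.decode}(a). Since $j(\lambda)$ is inaccessible there, $(U,\bar a)$ has a name in $V^{M_j}_{j(\lambda)}$. Let $D$ be the set of all $(\bbQ,q,\dot x)\in V^{M_j}_{j(\lambda)}$ such that, in some generic extension of $V$, there is an $M_j$-generic $g\subseteq\bbQ$ with $q\in g$ and $\dot x^g=(U,\bar a)$.

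Given $k,\bar b,\varphi,c$, let $w$ be the set of all $(\bbQ,q,\dot x)\in V_\lambda$ such that $q$ forces over $N_k$ that $\dot x$ is a pair $(U_0,\bar a_0)$ with
\[
M_k(\{F\circ u\mid F\in S_k,\ u\in U_0\})\models\varphi(\bar b\circ\bar a_0,k(c)).
\]
A filter generic over $M_j$ is generic over $j(N_k)$. So (\ref{e.sjk}) and the forcing theorem give
\begin{equation}\label{e.w}
N_{jk}\models\varphi(\bar a*\bar b,jk(c))\iff j(w)\cap D\ne\varnothing.
\end{equation}
Blocks fix $V_\lambda$ pointwise, so $w$ depends only on $\varphi$, $c$ and the $\equiv_0$-class of $(k,\bar b)$. Hence we may replace $(k,\bar b)$ by $(k',\bar b')$ on the left of (\ref{e.w}). Together with (a), this proves (b) for $m=0$. The induction step follows from Lemma~\ref{l.decode}(b).

Now apply (\ref{e.w}) with $k$ the identity and $\bar b=(\iota,\dots,\iota)$. It shows that the set $\{w\subseteq V_\lambda\mid j(w)\cap D\ne\varnothing\}$ determines the $\equiv_0$-class of $(j,\bar a)$. This gives (c) for $m=0$. The general case follows by induction, since $\Omega$ is inaccessible.
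\end{proof}

We turn to infinite products. Let $\langle j_n\mid n<\omega\rangle$ be a sequence of small blocks, and let $j_{<n}=j_0\cdots j_{n-1}$. Then $j_{<n+1}=j_{<n}(j_n)\circ j_{<n}$, so the maps $j_{<n}(j_n)$ form a linear iteration. Its direct limit embedding $j$ is a block, the {\bf product} of the $j_n$. We call such blocks {\bf limit blocks}. We have $j(\lambda)=\sup_nj_{<n}(\lambda)$ and $j=j_{<\ell}\,j_{\ge\ell}$, where $j_{\ge\ell}$ is the product of $\langle j_n\mid n\ge\ell\rangle$.

For $\vec a\in\prod_nS_{j_n}$, let $a_{<0}=\iota$ and $a_{<n}=a_0*\dots*a_{n-1}$, and put
\[
\textstyle\Pi\vec a=\bigoplus_na_{<n}\in S_j.
\]
We write $\Pi_{\ge\ell}\vec a$ for the trace of $j_{\ge\ell}$ formed in the same way from $\langle a_n\mid n\ge\ell\rangle$.

\begin{lemma}\label{l.rep}
In the above setting, the following hold:
\begin{itemize}
\item[(a)] Suppose $d_r=b^r_0*\dots*b^r_r$ for $r<\omega$, where $b^r_n\in S_{j_n}$. Then $\bigoplus_rd_r=\Pi\vec a\circ g_0$, where $a_n$ is definable in $N_{j_n}$ from $\bigoplus_{r}b^{n+r}_n$, and $g_0\in{}^\lambda\lambda$ is a fixed definable function.
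\item[(b)] Every $d\in S_j$ is of the form $\Pi\vec a\circ g$ with $g\in{}^\lambda\lambda$.
\item[(c)] For all $\ell$, we have $\Pi\vec a\circ g=u*\Pi_{\ge\ell}\vec a$ for some $u\in S_{j_{<\ell}}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), let $a_n(\omega\xi+r)$ be $\omega b^r_n(\xi)+r$ if $r>n$, be $b^n_n(\xi)$ if $r=n$, and be $0$ if $r<n$. By induction on $n\le r$ we get $a_{<n}(\omega\xi+r)=\omega\, b^r_{<n}(\xi)+r$. Hence $a_{<r+1}(\omega\xi+r)=d_r(\xi)$, and we take $g_0(\omega\xi+r)=\omega(\omega\xi+r)+r+1$.

For (b), let $d_r$ be the truncation of $d$ at $j_{<r+1}(\lambda)$. Then $d=(\bigoplus_rd_r)\circ g$ for some $g$, and we apply Lemma~\ref{l.decode}(b) and (a).

In (c) we may assume $g=\iota$, by (\ref{e.g}). Take
\[
u(\omega\xi+n)=\omega\,a_{<\min(n,\ell)}(\xi)+\max(n-\ell,0).\qedhere
\]
\end{proof}

Finally, we will verify smallness by means of the following theorem.

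\begin{fact}[Bukovsk\'y \cite{bu}; see also \cite{ffs}]\label{f.buk}
Let $M$ be an inner model of $W$, both satisfying $\zfc$, and let $\chi$ be an infinite cardinal of $M$. Suppose that for every function $h\in W$ from an ordinal into the ordinals there is $C\in M$ such that $h(\xi)\in C(\xi)$ and $|C(\xi)|^M\le\chi$ for all $\xi$. Then $W$ is a generic extension of $M$ by a $\chi^+$-c.c.\ poset.
\end{fact}

If moreover $W=M[x]$ with $x\subseteq\chi$, the poset can be taken to have size at most $2^\chi$ in $M$: pass to the complete Boolean algebra generated by the values of the statements $\xi\in\dot x$.

\section{Chang structures}\label{s.main}

\subsection{Outline}

The construction has three parts.
\begin{itemize}
\item[(A)] We show that the theory of a limit block depends only on finite-rank information about its factors. In particular, there are fewer than $\Omega$ such theories.
\item[(B)] We construct small blocks $J_\beta$, for $\beta<\Omega$, such that $J_{\beta'}J_\beta=J_\beta$ whenever $\beta'<\beta$.
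\item[(C)] We multiply $\omega_2$ sets of traces along these blocks. The result generates an elementary substructure of some $N_{J_\theta}$ which has $\aleph_2$ ordinals below $\theta$, but only $\aleph_1$ below $\lambda$.
\end{itemize}
A master condition for this substructure then gives the theorem.

\subsection{Part (A)}

In the next lemma, $\bar a_n$ and $\bar a'_n$ are tuples of one fixed length, and $\Pi\bar a$, $\Pi\bar a'$ are formed coordinatewise.

\begin{lemma}\label{l.omega}
Let $j,j'$ be the products of the small blocks $j_n,j'_n$ respectively. Suppose that $(j_n,\bar a_n)\equiv_{m_n}(j'_n,\bar a'_n)$ for all $n$, where $m_n>m$ and $\lim_nm_n=\infty$. Then $(j,\Pi\bar a)\equiv_m(j',\Pi\bar a')$.
\end{lemma}

\begin{proof}
We argue by induction on $m$. Suppose $m>0$ and $d=\Pi\vec b\circ g\in S_j$. Pick $b'_n$ with $(j_n,\bar a_n,b_n)\equiv_{m_n-1}(j'_n,\bar a'_n,b'_n)$. By the induction hypothesis, $\Pi\vec b'\circ g$ is a correct response to $d$. The other direction is symmetric.

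So let $m=0$. Fix $c_0\in V_\Omega$, and a countable hull $Z$ containing $c_0$ and all the sequences in the statement. We will find an elementary map from $Z\cap N_j$ into $N_{j'}$ that sends $\Pi\bar a,j(c_0)$ to $\Pi\bar a',j'(c_0)$.

We first construct maps $\sigma_n:Z\cap S_{j_n}\to S_{j'_n}$. Choose, by recursion on $r<\omega$, sequences $\vec b^{\,r}\in Z\cap\prod_nS_{j_n}$ and $\vec b'^{\,r}\in Z\cap\prod_nS_{j'_n}$ such that whenever $r<m_n$,
\[
(j_n,\bar a_n,b^0_n,\dots,b^{r-1}_n)\equiv_{m_n-r}(j'_n,\bar a'_n,b'^{\,0}_n,\dots,b'^{\,r-1}_n).
\]
At each step we may prescribe either of the two new sequences. The other exists by the definition of the relations $\equiv_i$, and can be found in $Z$ by elementarity. So we can arrange that the $\vec b^{\,r}$ enumerate $Z\cap\prod_nS_{j_n}$ and the $\vec b'^{\,r}$ enumerate $Z\cap\prod_nS_{j'_n}$.

For fixed $n$ and $r=m_n-1$, the displayed tuples are $\equiv_1$-equivalent. Apply this to the join of an enumeration of $Z\cap S_{j_n}$. We obtain maps $\sigma_n$ with the following properties:
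\begin{itemize}
\item[(i)] $(j_n,\bar x)\equiv_0(j'_n,\sigma_n\bar x)$ for all tuples $\bar x$, and $\sigma_n\bar a_n=\bar a'_n$.
\item[(ii)] For each $r$, we have $\sigma_n(b^r_n)=b'^{\,r}_n$ for all but finitely many $n$.
\end{itemize}

By (i) and Lemma~\ref{l.finite}(b), the map
\[
\sigma^\ell(x_0*\dots*x_{\ell-1})=\sigma_0x_0*\dots*\sigma_{\ell-1}x_{\ell-1}
\]
is well defined on $Z\cap S_{j_{<\ell}}$, and
\begin{equation}\label{e.sigma}
(j_{<\ell},\bar x)\equiv_0(j'_{<\ell},\sigma^\ell\bar x)\quad\text{for all tuples }\bar x.
\end{equation}
Since $\sigma_\ell\iota=\iota$, the map $\sigma^{\ell+1}$ extends $\sigma^\ell$. All ordinals below $\lambda$ are allowed as parameters in (\ref{e.sigma}). Hence the equation
\[
s(x(\xi))=(\sigma^\ell x)(\xi)\qquad(x\in Z\cap S_{j_{<\ell}},\ \xi<\lambda)
\]
defines a partial function $s$ on $j(\lambda)$. Considering truncations, we see that its domain includes the range of every $d\in Z\cap S_j$. For such $d$ put $\sigma d=s\circ d$. Then $\sigma$ extends every $\sigma^\ell$, and $\sigma(\Pi\bar a)=\Pi\bar a'$.

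Call $(v,v')$ an {\bf $\ell$-pair} if $v=\Pi_{\ge\ell}\vec b$ and $v'=\Pi_{\ge\ell}\vec b'$, where $\vec b,\vec b'\in Z$ and $\sigma_nb_n=b'_n$ for all $n\ge\ell$. In that case
\begin{equation}\label{e.pair}
\sigma(u*v)=\sigma u*v'\quad\text{for all }u\in Z\cap S_{j_{<\ell}}.
\end{equation}
To see this, write $u(\xi)=\omega u_0(\xi)+r(\xi)$ with $r(\xi)<\omega$. Then $\sigma u(\xi)=\omega\,\sigma u_0(\xi)+r(\xi)$. At a given $\xi$, the trace $u*v$ agrees with $u_0*b_\ell*\dots*b_{\ell+r(\xi)-1}$, and $\sigma u*v'$ agrees with the image of this finite product under $\sigma$.

By (ii) and Lemma~\ref{l.rep}(b),(c), we also have the following:
\begin{itemize}
\item[(iii)] If $d\in Z\cap S_j$, then for all large $\ell$ we can write $d=u*v$, where $u\in Z$ and $(v,v')$ is an $\ell$-pair.
\item[(iv)] If $y\in S_{j'_{<\ell_0}}$ and $w\in Z\cap S_{j'_{\ge\ell_0}}$, then for all large $\ell$ we can write $y*w=x_0*v'$, where $x_0\in S_{j'_{<\ell}}$ and $(v,v')$ is an $\ell$-pair.
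\end{itemize}

\begin{claim}\label{cl.tv}
Let $\bar d$ be a tuple from $Z\cap S_j$, and let $c\in Z\cap V_\Omega$. Suppose that
\[
N_{j'}\models\psi(x,j'(f),\sigma\bar d,j'(c))
\]
for some $x\in S_{j'}$ and $f\in V_\Omega$. Then there are such witnesses with $x\in\rng(\sigma)$ and $f\in Z$.
\end{claim}

\begin{proof}
By (iii) and (\ref{e.pair}), for some $\ell_0$ we can write $\bar d=\bar u*\bar v$ and $\sigma\bar d=\sigma\bar u*\bar v'$ using $\ell_0$-pairs. Consider the block $k=j_{<\ell_0}\,j'_{\ge\ell_0}$. By (\ref{e.sigma}) and Lemma~\ref{l.finite}(a), the hypothesis of the claim holds with $(k,\bar u*\bar v')$ in place of $(j',\sigma\bar d)$. This pair belongs to $Z$, so it has witnesses $y*w$ and $f$ with $y,w,f\in Z$. By (\ref{e.sigma}) and Lemma~\ref{l.finite}(a) again, $\sigma y*w$ and $f$ are witnesses for $(j',\sigma\bar d)$. We keep this $f$.

By (iii) and (iv), choose $\ell$ so large that $\sigma y*w=x_0*v'$ for an $\ell$-pair $(v,v')$, and $\sigma\bar d=\sigma\bar u_1*\bar v'_1$ using $\ell$-pairs. By Lemma~\ref{l.decode}(c), the statement ``$x_0*v'$ and $f$ are witnesses'' is expressed over $N_{j'_{<\ell}}$ by a formula $\psi^*(x_0,\sigma\bar u_1,j'_{<\ell}(z))$, where
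\[
z=\langle j'_{\ge\ell},v',\bar v'_1,f,c\rangle\in Z.
\]
By (\ref{e.sigma}), some trace $u$ satisfies $\psi^*(u,\bar u_1,j_{<\ell}(z))$ in $N_{j_{<\ell}}$, and we may take $u\in Z$. Then $\sigma u$ can replace $x_0$. So $\sigma u*v'=\sigma(u*v)$ is as required.
\end{proof}

Let $H=Z\cap N_j$, so $H\prec N_j$. Let $H'$ be the set of elements definable in $N_{j'}$ from parameters in $\rng(\sigma)\cup j'[Z\cap V_\Omega]$. Every element of $N_{j'}$ is definable from some $x$ and $j'(f)$, so Claim~\ref{cl.tv} and the Tarski-Vaught test give $H'\prec N_{j'}$. For $t\in H'$, apply the claim to the statements ``$t=x$'' and ``$t=j'(f)(x(0))$''. This yields
\[
H'\cap S_{j'}=\rng(\sigma),\qquad H'\cap M_{j'}=\{j'(f)(s(\xi))\mid f\in Z\cap{}^\lambda V_\Omega,\ \xi\in Z\cap j(\lambda)\}.
\]

For a relation $x$ on $\lambda$ and a tuple $\bar\xi$ from $Z\cap j_{<\ell}(\lambda)$ we have
\[
\bar\xi\in j(x)\iff\bar\xi\in j_{<\ell}(x)\iff s(\bar\xi)\in j'_{<\ell}(x)\iff s(\bar\xi)\in j'(x).
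\]
So $\tau(j(f)(\xi))=j'(f)(s(\xi))$ defines an isomorphism of $H\cap M_j$ onto $H'\cap M_{j'}$. It agrees with $s$ on $Z\cap j(\lambda)$, and so it fixes $\lambda$ and all elements of $Z\cap\lambda$. It follows that $\tau[d\cap H]=\sigma d\cap H'$ for every $d\in H\cap S_j$.

Let $\pi,\pi'$ be the transitive collapses of $H,H'$. We have shown that $\pi'\tau=\pi$ on $H\cap M_j$ and $\pi'\sigma=\pi$ on $H\cap S_j$. Hence the two collapsed structures have the same predicates $\bar M$ and $\bar S$. Both are transitive and satisfy $V=\bigcup_\alpha L(V^{\bar M}_\alpha,\bar S)$, so they are equal. Thus $\pi'^{-1}\pi$ is the elementary map we wanted.
\end{proof}

\begin{corollary}
There is $\rho<\Omega$ such that for all $m$, every pair $(j,\bar a)$ with $j$ a small or limit block is $\equiv_m$-equivalent to a pair in $V_\rho$.
\end{corollary}

\begin{proof}
It suffices to see that these pairs lie in fewer than $\Omega$ classes. For small blocks this is Lemma~\ref{l.finite}(c). For limit blocks, Lemmas~\ref{l.rep}(b) and~\ref{l.omega} show that the $\equiv_0$-class of a tuple is determined by finitely many elements of ${}^\lambda\lambda$ and a sequence of $\equiv_{n+1}$-classes of pairs $(j_n,\bar a_n)$ with $j_n$ small. Now use induction on $m$.
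\end{proof}

Fix the least such $\rho>\lambda$. A {\bf cap} is a block $e$ such that ${}^\lambda M_e\subseteq M_e$, $V_\rho\subseteq M_e$ and $\rho<e(\lambda)$. For caps, we write $(e,\bar b)\equiv^*_0(e',\bar b')$ if for all $\varphi$, $c\in V_\Omega$ and $x\in V_\rho$,
\[
M_e\models\varphi(\bar b,e(c),x)\iff M_{e'}\models\varphi(\bar b',e'(c),x).
\]
We define $\equiv^*_m$ from $\equiv^*_0$ by back and forth, as before. The $\equiv^*_0$-class of $(e,\bar b)$ is determined by the set of $(w,x)\in V_{\lambda+1}\times V_\rho$ with $(\bar b,x)\in e(w)$. So each $\equiv^*_m$ has fewer than $\Omega$ classes.

\begin{lemma}\label{l.cap}
Let $j$ be a limit block, and let $e,e'$ be caps. If $(j,\bar a)\equiv_m(j',\bar a')$ and $(e,\bar b)\equiv^*_m(e',\bar b')$, then $(je,\bar a*\bar b)\equiv_m(j'e',\bar a'*\bar b')$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.decode}(b) and induction, it suffices to treat $m=0$. By the choice of $\rho$ and Lemma~\ref{l.finite}(a), we may replace both $(j,\bar a)$ and $(j',\bar a')$ by a single pair $(k,\bar d)\in V_\rho$. As $M_e$ is closed under $\lambda$-sequences, its internal ultrapower by $k$ is $M_{ke}$, with ultrapower map $k\rst M_e$, and $S_{ke}\in M_e$. So $N_{ke}$, $\bar d*\bar b$ and $ke(c)$ are definable over $M_e$ from $k,\bar d,\bar b,e(\lambda),e(c)$. The same definitions work for $e'$.
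\end{proof}

Let $\mcT$ consist of the $\equiv_m$-classes of pairs whose block is small or limit, and the $\equiv^*_m$-classes, for all $m$. Then $|\mcT|<\Omega$. We write $\tp_m(j,\bar a)$ for the $\equiv_m$-class of $(j,\bar a)$.

\begin{definition}
Let $Y\subseteq\mcT$, and let $j$ be a small or limit block. A nonempty set $A\subseteq S_j$ is {\bf $Y$-good} if it is closed under joins and, for all $m$ and all tuples $\bar a$ from $A$,
\[
\{\tp_m(j,\bar a,b)\mid b\in A\}=Y\cap\{\tp_m(j,\bar a,b)\mid b\in S_j\}.
\]
For a cap $e$, the {\bf $Y$-good$^*$} subsets of $S_e$ are defined in the same way using $\equiv^*_m$.
\end{definition}

If $Z$ is a countably closed hull and $j\in Z$, then $Z\cap S_j$ is $(Z\cap\mcT)$-good by elementarity. The corresponding statement holds for caps.

\subsection{Part (B)}\label{ss.b}

For each inaccessible $\nu\in(\rho,\Omega)$, take a $(\nu+1)$-strong embedding with critical point $\lambda$ that sends $\lambda$ above $\nu$. Let $e$ be the ultrapower by the derived extender of length $\nu+1$. Then $e$ is a cap, $V_\nu\subseteq M_e$, and $e$ is supported by $\nu^{+M_e}<e(\lambda)$.

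Let $\mathcal Y(e)$ be the set of $Y\subseteq\mcT$ such that $S_e$ has a $Y$-good$^*$ subset of size at most $\aleph_1$. There are fewer than $\Omega$ possible values of $\mathcal Y(e)$. So we can choose such pairs $(\nu_\beta,e_\beta)$, for $\beta<\Omega$, with
\begin{equation}\label{e.hom}
\mathcal Y(e_\beta)=\mathcal Y(e_0)\quad\text{and}\quad\langle e_{\beta'}\mid\beta'<\beta\rangle\in V_{\nu_\beta}.
\end{equation}

Define a linear iteration $\pi_{\delta\alpha}:P_\delta\to P_\alpha$ of $P_0=V$, of length $\Omega$, together with ordinals $o_\alpha$. If $\alpha$ is zero or a successor, let $o_\alpha=0$. If $\alpha$ is a limit, let
\[
o_\alpha=\limsup_{\delta\to\alpha}\,(\pi_{\delta\alpha}(o_\delta)+1).
\]
At stage $\alpha$, apply the extender $\pi_{0\alpha}(\vec e\,)_{o_\alpha}$. Its critical point is $\kappa_\alpha=\pi_{0\alpha}(\lambda)$. Each $\pi_{0\alpha}$ is a block. By the form of the definition,
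\begin{equation}\label{e.self}
\parbox{4.1in}{from any successor stage $\delta$ on, the iteration is the one defined in $P_\delta$ from $\pi_{0\delta}(\vec e\,)$.}
\end{equation}

Let $\alpha(\beta)$ be the least $\alpha$ with $o_\alpha\ge\pi_{0\alpha}(\beta)$, and put
\[
I_\beta=\pi_{0,\alpha(\beta)},\qquad J_\beta=\pi_{0,\alpha(\beta)+1}.
\]

\begin{lemma}\label{l.iter}
Let $\beta<\Omega$.
\begin{itemize}
\item[(a)] $\alpha(\beta)$ exists, $I_\beta\in V_{\nu_\beta}$, and $J_\beta=I_\beta e_\beta$.
\item[(b)] If $\beta'<\beta$, then $J_{\beta'}I_\beta=I_\beta$ and $J_{\beta'}J_\beta=J_\beta$.
\item[(c)] If $\langle\beta_n\mid n<\omega\rangle$ increases to $\beta$, then $I_\beta$ is the product of the $J_{\beta_n}$.
\item[(d)] $I_\beta(\lambda)=\beta$ for all inaccessible $\beta$ in some club subset of $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Before stage $\alpha(\beta)$ only images of $\vec e\rst\beta$ are used, so this part of the iteration can be carried out in $V_{\nu_\beta}$. Suppose $o_\alpha<\pi_{0\alpha}(\beta)$ for all $\alpha<\nu_\beta$. By pressing down there are $\delta$ and $x$ such that $o_\alpha=\pi_{\delta\alpha}(x)$ for stationarily many $\alpha<\nu_\beta$. At such an $\alpha$ which is a limit of others, the definition gives $o_\alpha>\pi_{\delta\alpha}(x)$, a contradiction. So $\alpha(\beta)<\nu_\beta$. By minimality, $o_{\alpha(\beta)}=I_\beta(\beta)$. This proves (a), and shows that $\alpha(\beta)$ is strictly increasing in $\beta$.

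By (\ref{e.self}), the iteration maps from stage $\alpha(\beta')+1$ to the stages $\alpha(\beta)$ and $\alpha(\beta)+1$ are $J_{\beta'}(I_\beta)$ and $J_{\beta'}(J_\beta)$. This gives (b).

Suppose $\beta$ is a limit ordinal with $\cof(\beta)\ne\lambda$, and let $\alpha=\sup_{\beta'<\beta}\alpha(\beta')$. Every block is continuous at $\beta$, so $o_\alpha\ge\sup\pi_{0\alpha}[\beta]=\pi_{0\alpha}(\beta)$. Hence $\alpha(\beta)=\alpha$. With the previous paragraph, this gives (c). It also gives $I_\beta(\lambda)=\sup_{\beta'<\beta}J_{\beta'}(\lambda)$, from which (d) follows.
\end{proof}

\begin{lemma}\label{l.small}
Every $\pi_{0,\alpha+1}$ is small. In particular, every $J_\beta$ is small.
\end{lemma}

\begin{proof}
We use induction on $\alpha$. Let $M,S,N$ be the objects associated with the block $\pi_{0\alpha}$, and let $\nu=\pi_{0\alpha}(\vec\nu\,)_{o_\alpha}$. We will show that, in some generic extension of $V$,
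\begin{equation}\label{e.gen}
S\in M[g]\text{ for some $g$ generic over $M$ for a poset in }V^M_\nu.
\end{equation}

This suffices. Indeed, $S$ then has a name in $V_\nu^M\subseteq P_{\alpha+1}$, so $S\in P_{\alpha+1}[g]$. The ordinal $\nu'=\nu^{+P_{\alpha+1}}<\kappa_{\alpha+1}$ supports $\pi_{0,\alpha+1}$. By Lemma~\ref{l.decode}(a),
\[
{}^\lambda\nu'=\{F\circ a\mid F\in P_\alpha\cap{}^{\kappa_\alpha}\nu',\ a\in S\}.
\]
The models $P_\alpha$ and $P_{\alpha+1}$ have the same such functions $F$, so ${}^\lambda\nu'\in P_{\alpha+1}[g]$.

For $\alpha=0$, (\ref{e.gen}) is trivial. For successor $\alpha$ it follows from the induction hypothesis and Lemma~\ref{l.decode}(a). So let $\alpha$ be a limit.

Let $\delta$ range over the successor ordinals below $\alpha$ which are so large that $o_\alpha\in\rng(\pi_{\delta\alpha})$ and $\pi_{\delta'\alpha}(o_{\delta'})<o_\alpha$ for all $\delta'\in[\delta,\alpha)$. Write $k_\delta=\pi_{\delta\alpha}$. By (\ref{e.self}), $k_\delta$ is the block $I_\beta$ of $P_\delta$, where $\beta=k_\delta^{-1}(o_\alpha)$. Hence $\pi_{\delta\delta'}(k_\delta)=k_{\delta'}$. Let $S_\delta=P_\delta\cap{}^{\kappa_\delta}\kappa_\alpha$ be the set of traces of $k_\delta$ in the sense of $P_\delta$, and let $\chi_\delta=|S_\delta|^{P_\delta}$. Then $\chi=k_\delta(\chi_\delta)$ does not depend on $\delta$, and $\kappa_\alpha\le\chi<\nu$ by Lemma~\ref{l.iter}(a).

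Let $x\subseteq\kappa_\alpha$ be the natural code of a surjection $\omega\to S$ that is generic over $V$ for finite conditions. Then $W=M(x)$ is a model of $\zfc$ with $S\in W\subseteq N[x]$. Since $\nu$ is inaccessible in $M$, (\ref{e.gen}) will follow once we verify the hypothesis of Fact~\ref{f.buk} for $M,W,\chi$.

Let $h:\gamma\to\Omega$ be in $W$. It has a name in $N$, and a condition is a finite sequence of traces. So there are $y\in M$ and a formula $\varphi$ with this property: for each $\xi<\gamma$ there is $a\in S$ such that $h(\xi)$ is the unique $\eta$ with $N\models\varphi(\eta,\xi,y,a)$. Fix $\delta$ with $(\gamma,y)=k_\delta(\bar\gamma,\bar y)$.

Work in $P_\delta$. For $\xi<\bar\gamma$, let $D(\xi)$ be the set of ordinals $\eta$ such that, for some $F\in S_\delta$ and $(\bbQ,q,\dot U,\dot u)\in V_{\kappa_\delta}$, the condition $q$ forces that $\eta$ is the unique ordinal with
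\[
M_{k_\delta}(\{F'\circ u'\mid F'\in S_\delta,\ u'\in\dot U\})\models\varphi(\eta,k_\delta(\xi),k_\delta(\bar y),F\circ\dot u).
\]
Then $|D(\xi)|\le\chi_\delta$. Every ordinal belongs to $k_\delta(z)$ for some set $z$ of size at most $\kappa_\delta$. So we can choose $C(\xi)$ of size at most $\chi_\delta$ with $D(\xi)\subseteq k_\delta(C(\xi))$.

Now let $\xi<\gamma$, and pick a successor $\delta'\ge\delta$ with $\xi=k_{\delta'}(\xi')$. By the induction hypothesis $\pi_{0\delta'}$ is small; let $U={}^\lambda\nu''$, where $\nu''$ witnesses this. Then $U$ lies in a generic extension of $P_{\delta'}$ by a poset of rank below $\kappa_{\delta'}$. By Lemma~\ref{l.decode}(a), $S=\{F\circ u\mid F\in S_{\delta'},\ u\in U\}$. Therefore
\[
h(\xi)\in\pi_{\delta\delta'}(D)(\xi')\subseteq k_{\delta'}\bigl(\pi_{\delta\delta'}(C)(\xi')\bigr)=k_\delta(C)(\xi).
\]
So $k_\delta(C)\in M$ is the required function.
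\end{proof}

\subsection{Part (C)}

For the next two lemmas, fix a countably closed hull $Z$ of size $\aleph_1$, and say ``good'' for $(Z\cap\mcT)$-good. By the elementarity of $Z$, a nonempty set $A\subseteq S_j$ closed under joins is good if and only if the following holds for all $m$ and all tuples $\bar a$ from $A$:
\begin{equation}\label{e.good}
\parbox{4.1in}{There is $(j',\bar a')\in Z$ with $(j,\bar a)\equiv_{m+1}(j',\bar a')$, and for each $b'\in Z\cap S_{j'}$ there is $b\in A$ with $(j,\bar a,b)\equiv_m(j',\bar a',b')$.}
\end{equation}
If $A$ is good, the second half of (\ref{e.good}) holds for every pair $(j',\bar a')$ as in the first half. If $j$ is also small, we can choose $j'$ small. The same characterization applies to good$^*$ sets.

\begin{lemma}\label{l.hull}
Let $A\subseteq S_j$ be good, and let $X$ be the set of elements definable in $N_j$ from parameters in $A\cup j[Z\cap V_\Omega]$. Then
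\[
X\prec N_j,\qquad X\cap S_j=A,\qquad A\cap{}^\lambda\lambda=Z\cap{}^\lambda\lambda.
\]
\end{lemma}

\begin{proof}
Let $\bar a$ be a tuple from $A$ and $c\in Z\cap V_\Omega$. Take $(j',\bar a')$ as in (\ref{e.good}) with $m=0$.

An existential statement about $\bar a,j(c)$ that is true in $N_j$ is true of $\bar a',j'(c)$ in $N_{j'}$. There it has a witness definable from $b'$ and $j'(f)$ for some $b',f\in Z$. If $b\in A$ corresponds to $b'$, the same definition from $b$ and $j(f)$ gives a witness in $X$. So $X\prec N_j$.

If a formula defines $d\in S_j$ from $\bar a,j(c)$, it defines some $b'\in Z$ from $\bar a',j'(c)$. The corresponding $b\in A$ must be $d$. So $X\cap S_j=A$, and in particular $Z\cap{}^\lambda\lambda\subseteq A$. Finally, if $a\in{}^\lambda\lambda$ and $(j,a)\equiv_0(j',a')$, then $a=a'$. So $A\cap{}^\lambda\lambda\subseteq Z$.
\end{proof}

For a set $D$ of traces, let
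\[
\textstyle\cl(D)=\{(\bigoplus_rd_r)\circ g\mid d_r\in D,\ g\in Z\cap{}^\lambda\lambda\}.
\]
This set is closed under joins, because $Z$ is countably closed.

\begin{lemma}\label{l.prod}
\begin{itemize}
\item[(a)] Let $A\subseteq S_j$ be good, let $B\subseteq S_k$, and suppose $jk$ is small. Assume that either $j$ is small and $B$ is good, or $j$ is a limit block, $k$ is a cap and $B$ is good$^*$. Then $A*B$ is good.
\item[(b)] Let $j$ be the product of small blocks $j_n$, and let $A_n\subseteq S_{j_n}$ be good. Then $\cl(\bigcup_nA_0*\dots*A_n)$ is a good subset of $S_j$.
\item[(c)] If $A\subseteq S_j$ is good and $D\subseteq S_k$, then $\cl(A*D)=A*\cl(D)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use freely that good sets are closed under definability, by Lemma~\ref{l.hull}.

(a) Closure under joins follows from (\ref{e.join}). Given $m$ and $\bar a*\bar b$, take $(j',\bar a')$ and $(k',\bar b')$ in $Z$ as in (\ref{e.good}). By Lemma~\ref{l.finite}(b) or Lemma~\ref{l.cap}, we have $(jk,\bar a*\bar b)\equiv_{m+1}(j'k',\bar a'*\bar b')$. Any element of $Z\cap S_{j'k'}$ is $a'*b'$ with $a',b'\in Z$. Take the corresponding $a\in A$ and $b\in B$. By the same lemmas, $a*b$ is as required in (\ref{e.good}).

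(b) Call the set in question $C$. Since $\iota\in A_n$, the sets $A_0*\dots*A_n$ increase with $n$. After reindexing joins, Lemma~\ref{l.rep}(a) therefore shows that
\[
\textstyle C=\{\Pi\vec a\circ g\mid\vec a\in\prod_nA_n,\ g\in Z\cap{}^\lambda\lambda\}.
\]
Given $m$ and a tuple $\Pi\bar a\circ\bar g$ from $C$, choose $(j'_n,\bar a'_n)\in Z$ with $j'_n$ small and $(j_n,\bar a_n)\equiv_{m+n+2}(j'_n,\bar a'_n)$. The sequence of these pairs is in $Z$, and so is the product $j'$ of the $j'_n$. By Lemma~\ref{l.omega},
\[
(j,\Pi\bar a\circ\bar g)\equiv_{m+1}(j',\Pi\bar a'\circ\bar g).
\]
Any element of $Z\cap S_{j'}$ is $\Pi\vec b'\circ g$ with $\vec b',g\in Z$. Pick $b_n\in A_n$ with $(j_n,\bar a_n,b_n)\equiv_{m+n+1}(j'_n,\bar a'_n,b'_n)$. By Lemma~\ref{l.omega} again, $\Pi\vec b\circ g\in C$ is as required in (\ref{e.good}).

(c) The inclusion $\subseteq$ follows from (\ref{e.join}) and (\ref{e.g}). Conversely, by (\ref{e.g}) an element of $A*\cl(D)$ has the form $a*\bigoplus_rd_r$ with $a\in A$ and $d_r\in D$. Write $a(\xi)=\omega a_0(\xi)+r(\xi)$ with $r(\xi)<\omega$, and let $g(\xi)=\omega\xi+r(\xi)$. Then $a_0,g\in A$, so $g\in Z$, and the element equals $(\bigoplus_r(a_0*d_r))\circ g$.
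\end{proof}

We now choose the hull. Since $\Omega$ is Mahlo, stationarily many inaccessible $\beta<\Omega$ satisfy $I_\beta(\lambda)=\beta$. For each of them, use $\ch$ to pick a countably closed hull $Z_\beta$ of size $\aleph_1$ containing $\vec e$, $\mu$ and $\beta$. By pressing down, there is a stationary set $R$ of such $\beta$ on which
\[
Y=Z_\beta\cap\mcT\quad\text{and}\quad B^-=Z_\beta\cap{}^\lambda\beta
\]
are constant.

Define an increasing sequence $\langle\beta_i\mid i<\omega_2\rangle$ as follows. If $\cof(i)=\omega$, let $\beta_i=\sup_{h<i}\beta_h$. Otherwise let $\beta_i$ be the least element of $R$ above all earlier terms. Let $\theta=\beta_{\omega_2}$ be any element of $R$ above the whole sequence. We will show that $\theta$ satisfies Theorem~\ref{t.main}.

Fix the following notation:
\begin{itemize}
\item $Z=Z_\theta$, so that ``good'' means $Y$-good.
\item $K_i=J_{\beta_i}$. Thus $K_hK_i=K_i$ for $h<i\le\omega_2$.
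\item If $\cof(i)\ne\omega$, then $B_i=Z_{\beta_i}\cap S_{K_i}$. This set is good and includes $B^-$.
\item If $\cof(i)=\omega$, then $B^*_i$ is a good$^*$ set of traces of $e_{\beta_i}$, of size at most $\aleph_1$. It exists by (\ref{e.hom}), since $Z\cap S_{e_0}$ is good$^*$.
\end{itemize}

Suppose $h<i$ and $\cof(i)\ne\omega$. Regarding $B^-$ as a set of traces of $K_h$, we have
\begin{equation}\label{e.absorb}
K_h(\beta_i)=\beta_i\quad\text{and}\quad B_i\subseteq B^-*B_i.
\end{equation}
To see this, write $I=I_{\beta_i}$. The first assertion follows from $K_hI=I$ and $I(\lambda)=\beta_i$. Since $K_i=Ie_{\beta_i}$, each $b\in B_i$ is $I(c)\circ t$ for some $t\in B^-$ and $c\in Z_{\beta_i}\cap S_{e_{\beta_i}}$. Let $b_0=I(c)\rst\lambda$, an element of $B_i$. Then $K_h(b_0)=I(c)\rst K_h(\lambda)$, so $b=t*b_0$.

\begin{lemma}\label{l.chain}
There are sets $A_{h,i}\subseteq S_{K_i}$, for $h<i\le\omega_2$, such that:
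\begin{itemize}
\item[(a)] $A_{h,i}$ is good, and has size at most $\aleph_1$ if $i<\omega_2$.
\item[(b)] $A_{h,h+1}=B_{h+1}$, and $A_{h,i}=A_{h,h'}*A_{h',i}$ whenever $h<h'<i$.
\item[(c)] If $\cof(i)>\omega$, then $B_i\subseteq A_{h,i}=\bigcup_{h<h'<i}A_{h,h'}*B_i$.
\end{itemize}
\end{lemma}

\begin{proof}
We proceed by recursion on $i$. Good sets contain $\iota$, so (a) and (b) imply
\begin{equation}\label{e.mono}
B^-\subseteq A_{h,h'}\subseteq A_{h,h''}\quad\text{for }h<h'\le h''.
\end{equation}
The bound on sizes will be immediate from $\ch$.

If $i=i_0+1$, let $A_{i_0,i}=B_i$, and let $A_{h,i}=A_{h,i_0}*B_i$ for $h<i_0$. These sets are good by Lemma~\ref{l.prod}(a), and (b) follows from associativity.

If $\cof(i)>\omega$, define $A_{h,i}$ by the formula in (c). Each $A_{h,h'}*B_i$ is good by Lemma~\ref{l.prod}(a), and includes $B_i$ by (\ref{e.absorb}) and (\ref{e.mono}). For $h'<h''<i$ we have
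\[
A_{h,h'}*B_i\subseteq A_{h,h'}*(A_{h',h''}*B_i)=A_{h,h''}*B_i.
\]
So $A_{h,i}$ is the union of a chain of good sets of uncountable cofinality, and is therefore good. Again (b) follows from associativity.

If $\cof(i)=\omega$, let
\[
\textstyle C_h=\cl\bigl(\bigcup_{h<h'<i}A_{h,h'}\bigr),\qquad A_{h,i}=C_h*B^*_i,
\]
where $C_h$ is regarded as a set of traces of $I_{\beta_i}$. Pick $h=i_0<i_1<\cdots$ cofinal in $i$. By Lemma~\ref{l.iter}(c), $I_{\beta_i}$ is the product of the blocks $K_{i_{n+1}}$. Applying Lemma~\ref{l.prod}(b) to the sets $A_{i_n,i_{n+1}}$, we see that $C_h$ is good. Since $K_i=I_{\beta_i}e_{\beta_i}$ is small, $A_{h,i}$ is good by Lemma~\ref{l.prod}(a). Finally, $C_h=A_{h,h'}*C_{h'}$ by Lemma~\ref{l.prod}(c), and (b) follows.
\end{proof}

Let $A=A_{0,\omega_2}$ and $N=N_{J_\theta}$. Let $X\prec N$ be the structure generated by $A$ as in Lemma~\ref{l.hull}.

\begin{lemma}\label{l.x}
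\begin{itemize}
\item[(a)] $Z\cap N\subseteq X$ and $X\cap\lambda=Z\cap\lambda$.
\item[(b)] If $i\le\omega_2$ and $\cof(i)>\omega$, then $\beta_i\in X$ and $A\cap{}^\lambda\beta_i=\bigcup_{0<h<i}A_{0,h}$.
\item[(c)] $|X\cap\theta|=|X|=\aleph_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Each element of $Z\cap N$ is definable from a trace in $B_{\omega_2}\subseteq A$ and some $J_\theta(c)$ with $c\in Z$. The rest of (a) follows from Lemma~\ref{l.hull}, applied to constant functions.

For (b), the constant function with value $\beta_i$ lies in $B_i\subseteq A$, so $\beta_i\in X$. The inclusion $\supseteq$ holds because $K_h(\lambda)<K_h(\beta_i)=\beta_i$.

Conversely, let $d\in A\cap{}^\lambda\beta_i$. We first check that $d\in A_{0,i}$. If $i<\omega_2$, write $d=a*b$ with $a\in A_{0,i}$ and $b\in A_{i,\omega_2}$. The values of $d$ are below $K_i(\lambda)$, so we may replace $b$ by its truncation at $\lambda$. That truncation is in $Z$ by Lemma~\ref{l.hull}. Hence $d=K_i(b)\circ a\in A_{0,i}$, by the same lemma.

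Now write $d=a*b$ with $a\in A_{0,h}$, $h<i$ and $b\in B_i$. Since $K_h(\beta_i)=\beta_i$, we may replace $b$ by its truncation at $\beta_i$, which lies in $B^-\subseteq A_{h,h+1}$. So $d\in A_{0,h+1}$.

Clause (c) follows from (b) and $|A|\le\aleph_2$.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}

Let $\bbS=\bbS(\mu,\theta)$, and let $G$ be $\bbS$-generic. If $z:\mu\to\theta$ is in $V$, then by density there is $\alpha$ such that $z(\zeta)=G(\alpha+\zeta,0)$ for all $\zeta<\mu$. Thus
\begin{equation}\label{e.closed}
({}^\mu\theta)^V\subseteq L[G].
\end{equation}
Clause (a) follows, since $L[G]\subseteq V[G]$ and $G$ collapses every ordinal below $\theta$ to size at most $\mu$.

We turn to (b). Use G\"odel pairing to code triples of ordinals by nonzero ordinals. Say that a trace {\bf codes} $p\in\bbS$ if its nonzero values are exactly the codes of the triples in $p$. As $\mu<\lambda$, every condition has a code in ${}^\lambda\theta$. Hence $\bbS\in Z\cap N$.

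Suppose (b) fails for some $G$. A counterexample $F:[\theta]^{<\omega}\to\theta$ lies in $L_\Omega[G]\subseteq N[G]$. So there are $p\in\bbS$ and a name $\dot F\in N$ such that $p$ forces over $V$ that $\dot F$ is a counterexample in $L[\dot G]$. By elementarity we may take $p,\dot F\in Z$, and then $p,\dot F,\bbS\in X$. Let
\[
\bbP=\{q\in\bbS\cap X\mid q\supseteq p\}.
\]

\begin{claim}
$\gma$ applies to $\bbP$.
\end{claim}

\begin{proof}
We have $|\bbP|\le\aleph_2$, and the union of two compatible elements of $\bbP$ is their greatest lower bound. Each element of $\bbS\cap X$ has a code in $X\cap{}^\lambda\theta\subseteq A$. The join of codes for a descending $\omega$-sequence codes its union, and $A$ is closed under joins. So such unions are in $\bbP$ as well.

For the chain condition, let $Q_h$ be the set of conditions with a code in $A_{0,h}$, where $0<h<\omega_2$. These sets increase with $h$ and have size at most $\aleph_1$. By Lemma~\ref{l.x}(b) their union is $\bbS\cap X$. Enumerate this union as $\langle q_\zeta\mid\zeta<\omega_2\rangle$.

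Let $\langle p_i\mid i<\omega_2\rangle$ be a sequence from $\bbP$. Let $E$ be the club of limit ordinals $i$ such that for all $h<i$,
\[
\textstyle Q_{h+1}\subseteq\{q_\zeta\mid\zeta<i\}\quad\text{and}\quad p_h\in\bigcup_{0<h'<i}Q_{h'}.
\]
Suppose $i\in E$ has cofinality $\omega_1$. Since $\beta_i\in X$, the condition $p_i\rst(\beta_i\times\mu)$ has a code in $A\cap{}^\lambda\beta_i$. By Lemma~\ref{l.x}(b), it equals $q_{f(i)}$ for some $f(i)<i$.

Now suppose $i<i'$ and $f(i)=f(i')$. The domain of $p_i$ is contained in $\beta_{i'}\times\mu$, and $p_{i'}\rst(\beta_{i'}\times\mu)\subseteq p_i$. So $p_i\cup p_{i'}\in\bbP$.
\end{proof}

For $s\in[X\cap\theta]^{<\omega}$, consider the set of $q\in\bbP$ that force $\dot F(s)=\zeta$ for some $\zeta\in X$. It is dense in $\bbP$, because $X\prec N$ and the forcing relation for such statements is absolute between $N$ and $V$. By $\gma$, some filter on $\bbP$ meets all these sets. Let $q^*$ be its union.

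The function $q^*$ has size at most $\aleph_2\cdot\mu=\mu$. Its domain is contained in $\theta\times\sup(X\cap\mu)$, and $\sup(X\cap\mu)<\mu$ since $X\cap\mu=Z\cap\mu$ has size $\aleph_1$. So $q^*$ is a condition in $\bbS$ extending $p$. It forces that $x=X\cap\theta$ is closed under $\dot F$. By (\ref{e.closed}) and Lemma~\ref{l.x}, it also forces that $x\in L[\dot G]$, and that $|x|=\aleph_2$ and $|x\cap\mu|=\aleph_1$ there. This contradicts the choice of $p$ and $\dot F$, and proves Theorem~\ref{t.main}.\qed

\section{Discussion}

\subsection{The exact strength}

Under $\ch$, the strength of (\ref{e.cc}) now lies between $o(\kappa)=\kappa^{+\omega}$ and a cardinal that is strong up to a Mahlo cardinal. We have not determined it exactly. We used $\Omega$ to have truth predicates and to press down on inaccessible cardinals, and our extenders are much longer than the counting of types appears to require. Mitchell's bounds \cite{mi} for the sharp of the Chang model suggest the following question.

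\begin{question}
Is $(\aleph_3,\aleph_2)\chang(\aleph_2,\aleph_1)$ consistent relative to a cardinal $\kappa$ that is $(\kappa+\omega_1)$-strong?
\end{question}

\subsection{Larger substructures}

To obtain $(\aleph_4,\aleph_3)\chang(\aleph_3,\aleph_2)$ in the same way, one would need good sets closed under joins of length $\omega_1$. The proof of Lemma~\ref{l.omega} does not extend to products of that length. It uses finite ranks $m_n$ that tend to infinity, and no function from $\omega_1$ to $\omega$ does so. Schindler \cite{s1} showed that this instance, together with $2^{\aleph_1}=\aleph_2$, already gives an inner model with a strong cardinal.

\begin{question}
Does $(\aleph_4,\aleph_3)\chang(\aleph_3,\aleph_2)$ imply that there is an inner model with a Woodin cardinal?
\end{question}

\end{document}
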